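\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amssymb,amsmath,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\dist}{dist}

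\begin{document}

\begin{center}
{\Large A sharp delocalization threshold for the lowest eigenfunctions\\[2pt] of randomly perforated domains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{15cm}
{\small {\bf Abstract:} We study the Dirichlet Laplacian in a bounded domain of $\R^d$, $d\geq5$, from which Poisson distributed balls of radius $a_\eps$ and typical distance $\eps$ are removed. We let the density of capacity diverge. We prove that the bottom of the spectrum has a sharp transition at $a_\eps=b_*\,\eps|\log\eps|^{-2/(d(d-2))}$, where $b_*$ is given by a variational formula. Below this size, the eigenfunctions and the recentred eigenvalues converge to those of the domain without holes, and simple eigenvalues obey a central limit theorem. This covers all radii $\eps^\alpha$ with $1<\alpha<\frac d{d-2}$. Above this size, the eigenfunctions concentrate on sets of vanishing volume.}
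\end{minipage}
\end{center}

\bigskip

This paper is about the lowest Dirichlet eigenvalues of a domain with many small random holes, a question known as the crushed ice problem. When the density of capacity of the holes stays bounded, they act as a constant potential: they shift the eigenvalues and, in the limit, leave the eigenfunctions unchanged. When their size is comparable to their distance, the low eigenvalues are instead produced by rare regions with few holes. We determine, in dimensions $d\geq5$, where the first behaviour ends.

\smallskip

Let $D\subset\R^d$ be a bounded Lipschitz domain and let $\Phi_0$ be a Poisson point process of unit intensity. We set
\begin{equation}\label{holes}
D^\eps:=D\setminus H^\eps,\qquad H^\eps:=\bigcup_{z\in\Phi_0}\overline{B_{a_\eps}(\eps z)}.
\end{equation}
The balls may overlap. We denote by $\lambda_1^\eps\leq\lambda_2^\eps\leq\dots$ the Dirichlet eigenvalues of $-\Delta$ in $D^\eps$, and by $\varphi^\eps_k$ orthonormal eigenfunctions, extended by zero. For $D$ itself we write $\lambda_k$ and $\varphi_k$. With $\kappa:=(d-2)|\mathbb S^{d-1}|$ the capacity of the unit ball, let
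\begin{equation}\label{parameters}
\sigma_\eps^2:=\kappa\,a_\eps^{d-2}\eps^{-d},\qquad N_\eps:=(\eps\sigma_\eps)^{-d}.
\end{equation}
Thus $\sigma_\eps^2$ is the density of capacity, $\sigma_\eps^{-1}$ is the screening length, and $N_\eps$ is the mean number of holes in a cube of that side. We assume throughout that
\begin{equation}\label{regime}
\eps^{\frac d{d-2}}\ll a_\eps\ll\eps,\qquad\text{that is,}\qquad\sigma_\eps\to\infty\quad\text{and}\quad N_\eps\to\infty .
\end{equation}

\bigskip

For bounded $\sigma_\eps$, the limit problem goes back to \cite{Kac,RT,CM}; see \cite{GHV} for overlapping holes with random radii. Central limit theorems for the eigenvalues in $d=3$ are due to Figari, Orlandi and Teta \cite{FOT} and to Ozawa \cite{Oz}, who also considers growing densities of capacity. Biskup, Fukushima and K\"onig \cite{BFK} treated a lattice analogue in all dimensions. Eigenvalue fluctuations for holes in dimensions $d\geq2$ are the subject of the recent preprint \cite{BF}.

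In the regime \eqref{regime}, with radii of order $\eps^\alpha$, Giunti \cite{G} proved that the solution of $-\Delta u_\eps=f$ in $D^\eps$ is asymptotic to $\sigma_\eps^{-2}f$, and derived Darcy's law for the Stokes system; see also \cite{Sato}. The limit operator is then a multiple of the identity. It therefore does not identify the eigenfunctions or the gaps $\lambda^\eps_{k+1}-\lambda^\eps_k$, for which one needs a relative precision $o(\sigma_\eps^{-2})$. For periodic holes, such precision is reached by factoring out the periodic ground state \cite{Van}. This does not transfer directly to Poisson holes, since in the whole space their spectrum starts at zero.

\bigskip

For $a_\eps\sim\eps$, the role of large clearings is described in Sznitman's book \cite{Sz}. The work closest to ours is that of Merkl and W\"uthrich \cite{MW}, on soft Poissonian potentials with a logarithmically small coupling. They show that for $d\geq4$ the leading order of the principal eigenvalue has a phase transition: it equals the mean of the potential for small coupling, and is strictly smaller for large coupling. Related transitions for the annealed survival probability among hard traps are found in \cite{BBH}. In the physics literature, weak disorder is predicted to be irrelevant at the spectral edge for $d>4$, up to the effect of rare regions \cite{SGR}. We know of no earlier proof that the ground state is extended throughout such a weak disorder phase, nor of a description of the gaps and the fluctuations there.

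\bigskip

The threshold is determined by the least entropy needed to create a bound state. For measurable $\rho:\R^d\to[0,\infty)$, let $I(\rho):=\int_{\R^d}(\rho\log\rho-\rho+1)$ and
\begin{equation}\label{Istar}
I_*:=\inf\Bigl\{I(\rho)\ :\ \int_{\R^d}|\nabla\psi|^2+(\rho-1)\psi^2<0\ \text{ for some }\psi\in C^\infty_0(\R^d)\Bigr\}.
\end{equation}
Taking $\rho=\1_{\R^d\setminus B_R}$ with $R$ large shows that $I_*<\infty$. For $d\geq4$ we have $I(\rho)\geq\frac12\int(1-\rho)_+^{d/2}$, so Sobolev's inequality gives $I_*>0$. We set
\[
b_\eps:=\frac{a_\eps}{\eps}\,|\log\eps|^{\frac2{d(d-2)}},\qquad b_*:=\Bigl(\frac{I_*}{d\,\kappa^{d/2}}\Bigr)^{\frac2{d(d-2)}}.
\]

\begin{thm}\label{t.main}
Let $d\geq5$ and assume \eqref{regime}.
\begin{itemize}
\item[(a)] Let $\limsup_{\eps\downarrow0}b_\eps<b_*$. There are deterministic constants $E_\eps=(1+o(1))\sigma_\eps^2$ such that, for every $k\geq1$,
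\begin{equation}\label{deloc}
\lambda_k^\eps-E_\eps\to\lambda_k,\qquad\dist_{L^2(D)}\bigl(\varphi_k^\eps,\ \mathrm{span}\{\varphi_j:\lambda_j=\lambda_k\}\bigr)\to0\qquad\text{in probability.}
\end{equation}
Moreover, let $J$ be a finite set of indices such that $\lambda_k$ is simple for all $k\in J$, and let $E_{k,\eps}$ be a median of $\lambda^\eps_k$. Then
\begin{equation}\label{clt}
\Bigl(\frac{\lambda_k^\eps-E_{k,\eps}}{\sigma_\eps^2\,\eps^{d/2}}\Bigr)_{k\in J}
\end{equation}
converges in law to a centred Gaussian vector with covariance $\bigl(\int_D\varphi_k^2\varphi_l^2\bigr)_{k,l\in J}$.

\item[(b)] Let $\liminf_{\eps\downarrow0}b_\eps>b_*$. There is $c>0$ such that, for every $k\geq1$,
\[
\P\bigl(\lambda_k^\eps\leq(1-c)\sigma_\eps^2\bigr)\to1,\qquad\text{and}\qquad\|\varphi_k^\eps\|_{L^1(D)}\to0\quad\text{in probability.}
\]
\end{itemize}
\end{thm}

Part $(a)$ is the main result. Part $(b)$ shows that its range is optimal, by the same rare-region mechanism as in \cite{MW}.

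\bigskip

The proof starts from the key idea of \cite{G}, which builds on \cite{CM,GHV}. The holes are divided into isolated ones, treated with explicit oscillating test functions, and clusters, treated by the subadditivity of capacity. We observe that the clusters are negligible outside an event whose probability is superexponentially small in $N_\eps$. The method therefore applies simultaneously in all windows of the size of the screening length, including the atypical ones. In each window it yields an operator $-\Delta+\rho$, and in case $(a)$ all the densities that occur satisfy $I(\rho)<I_*$.

We then have to pass from the screening length to the size of $D$, which may be exponentially larger in $N_\eps$. We do so by a bootstrap for the ground state $u$ on a torus. If the local averages of $u$ are of order one, the measure $u^2\,dx$ satisfies a Poincar\'e inequality. Nash's argument \cite{Nash} then shows that the Green function is square integrable at large distances, because $d\geq5$. This bounds the effect of adding one hole, and concentration forces the local averages to be close to one. A continuity argument closes the loop. The combination of Green function bounds with concentration is borrowed from quantitative stochastic homogenization \cite{GO}, and the local estimates use compactness in the spirit of \cite{AL}. Once $u$ is controlled, we factor it out as in \cite{Van}. The eigenvalues fluctuate like a linear statistic of the centres, as in \cite{BFK}.

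\begin{rem}
We add some comments on the scope of Theorem \ref{t.main}.
\begin{itemize}
\item[$(i)$] If $a_\eps=\eps^\alpha$ with $1<\alpha<\frac d{d-2}$, then $b_\eps\to0$ and part $(a)$ applies. In particular, $\lambda_2^\eps-\lambda_1^\eps\to\lambda_2-\lambda_1>0$ in probability.
\item[$(ii)$] For $d\leq3$, wide and shallow wells show that $I_*=0$. The borderline dimension $d=4$ and the critical case $b_\eps\to b_*$ are not covered.
\item[$(iii)$] The constant $E_\eps$ is defined as an expectation in Section \ref{s.a}. We do not expand it beyond the leading order.
\end{itemize}
\end{rem}

Section \ref{s.setting} fixes the notation and states the local results. Section \ref{s.uniform} contains the bounds on the ground state of the torus. Parts $(a)$ and $(b)$ are proved in Sections \ref{s.a} and \ref{s.b}. The lemmas of Section \ref{s.setting} are proved in Section \ref{s.appendix}.

\section{Setting and notation}\label{s.setting}

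We write $\sigma,N$ for $\sigma_\eps,N_\eps$ and dilate space by the factor $\sigma$. The centres become a Poisson process of intensity $N$, and the radius becomes $a:=\sigma a_\eps$, with
\[
\kappa\,a^{d-2}=N^{-1}.
\]
Let $L$ be the least power of two such that $(-\frac L2,\frac L2)^d$ contains the $2$-neighbourhood of $\sigma D$, and let $\T:=\R^d/L\Z^d$. We denote by $\Phi$ the dilated process restricted to this cube. We view it as a Poisson process on $\T$, or as a periodic subset of $\R^d$. We set
\[
H:=\bigcup_{z\in\Phi}\overline{B_a(z)},\qquad O:=\T\setminus H,\qquad n:=NL^d .
\]
Then $\sigma D\cap O=\sigma D^\eps$, and $n$ is comparable to $N\sigma^d=\eps^{-d}$. Functions on $O$ are extended by zero.

By \eqref{parameters} we have $I_*N=(b_*/b_\eps)^{d(d-2)/2}\,d\,|\log\eps|$. Hence there are constants $0<I_1<I_0<I_*<I_2$ such that, for small $\eps$,
\begin{equation}\label{cases}
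n\leq e^{I_1N}\quad\text{in case $(a)$},\qquad\qquad\sigma^d\geq e^{I_2N}\quad\text{in case $(b)$}.
\end{equation}

\subsection{Notation}
All statements are for $\eps$ small enough. The constants in $\lesssim$ depend only on $d$, $D$, the constants $I_j$ and, where present, the index $k$ of an eigenvalue. For a power of two $K\leq L$, we write $\cQ_K$ for the partition of $\T$ into dyadic cubes of side $K$. The cube $jQ$ is concentric with $Q$ and has $j$ times its side.

If $v\geq0$ satisfies $-\Delta v\leq10v+F$ in $B_1(x)$, then
\begin{equation}\label{sub}
\sup_{B_{1/2}(x)}v\lesssim\|v\|_{L^1(B_1(x))}+\sup_{B_1(x)}|F|.
\end{equation}
By Kato's inequality, this applies to the modulus of a solution with Dirichlet conditions, extended by zero.

We write $\Phi+z$ for the configuration with the point $z$ added, and $D_zF:=F(\Phi+z)-F(\Phi)$. Objects associated with $\Phi+z$ carry a superscript $+$. We use the Poincar\'e inequality and Mecke's formula \cite{LP}:
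\begin{equation}\label{poisson}
\Var F\leq N\int_\T\E\bigl[|D_zF|^2\bigr]dz,\qquad\E\Bigl[\sum_{z\in\Phi}F(\Phi,z)\Bigr]=N\int_\T\E\bigl[F(\Phi+z,z)\bigr]dz .
\end{equation}
We also need the following form of concentration.

\begin{lem}\label{l.conc}
Let $|F|\leq1$ and $\vartheta,t\in(0,1]$. Assume that, on an event $\cG$, the function $z\mapsto ND_zF$ has norm at most $\vartheta$ both in $L^2(\T)$ and in $L^\infty(\T)$. Then
\[
\P\bigl(|F-\E F|\geq2t\bigr)\leq2e^{-Nt^2/(4\vartheta)}+4t^{-2}n\,\P(\cG^c).
\]
\end{lem}

\subsection{On the local geometry of the holes}
Let $\pi:=N^{-1}\sum_{z\in\Phi}\delta_z$. For a Radon measure $\nu$ on $\R^d$, let $\nu_x$ be its translate by $-x$. We metrize vague convergence by
\[
\dd(\nu,\nu'):=\sum_{j\geq1}2^{-j}\min\Bigl\{1,\ \sup\Bigl\{\int f\,d(\nu-\nu'):f\in C^1_0(B_j),\ |f|\leq1,\ |\nabla f|\leq1\Bigr\}\Bigr\}.
\]
We identify a density with its measure, and set $I=\infty$ on measures without density. The sets $\cK_s:=\{I\leq s\}$ are compact and translation invariant. Their elements are locally equi-integrable, so vague convergence in $\cK_s$ is weak convergence in $L^1_{loc}$.

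We recall that the empirical measure of a Poisson process of intensity $N$ on $\R^d$ satisfies a large deviation principle with speed $N$ and rate $I$; this is an instance of the abstract G\"artner--Ellis theorem \cite[Sections 4.5--4.6]{DZ}. That is, a closed set $C$ has probability at most $e^{-N(\inf_CI-o(1))}$, and an open set containing $\rho$ has probability at least $e^{-N(I(\rho)+o(1))}$.

\smallskip

Given $\delta\in(0,1]$, let $r:=\delta N^{-1/d}$, so that $a\ll r\ll1$. A centre is \emph{bad} if another centre lies within distance $4r$, and \emph{good} otherwise. We write $\Phi^b_\delta$ for the set of bad centres. Let $w_z$ be the continuous function that is $0$ in $B_a(z)$, $1$ outside $B_r(z)$, and harmonic in between. With $c_r:=\kappa(a^{2-d}-r^{2-d})^{-1}=(1+o(1))N^{-1}$, it satisfies
\begin{equation}\label{cell}
\int|\nabla w_z|^2=c_r,\qquad\int|\nabla w_z|+\int(1-w_z)\lesssim\frac rN,\qquad\int\nabla w_z\cdot\nabla v=c_r\fint_{\partial B_r(z)}v
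\end{equation}
for every $v\in H^1$ vanishing on $B_a(z)$. The oscillating test function is $w:=\min_{z\in\Phi}w_z$. It vanishes on $H$, and $|\nabla w|^2\leq\sum_z|\nabla w_z|^2$.

\begin{lem}\label{l.hom}
Consider, along a sequence $\eps\downarrow0$, deterministic configurations in $\R^d$ such that
\begin{equation}\label{hyp.hom}
\pi\to\rho\in L^1_{loc}\ \text{ vaguely},\qquad\lim_{\delta\downarrow0}\limsup_{\eps\downarrow0}N^{-1}\#(\Phi^b_\delta\cap B_R)=0\ \text{ for every }R.
\end{equation}
Let $\Omega\subset\R^d$ be open. Let $v_\eps\in H^1_{loc}(\Omega)$ solve $-\Delta v_\eps=f_\eps$ in $\Omega\setminus H$ with Dirichlet conditions on $H$, where $v_\eps$ and $f_\eps$ are bounded in $L^\infty(\Omega)$. Then, along a subsequence, $v_\eps\to U$ strongly in $L^2_{loc}$ and weakly in $H^1_{loc}$, $f_\eps\rightharpoonup f$ weakly-$*$, and $-\Delta U+\rho U=f$ in $\Omega$.
\end{lem}

For the rest of this section, and in Sections \ref{s.uniform} and \ref{s.a}, we are in case $(a)$. We fix $M:=30I_*$.

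\begin{lem}\label{l.geometry}
There are sets of configurations $\cG=\cG_\eps$ with $\P(\cG^c)\leq n^{-25}$ such that, with $\cG^+:=\cG\cup\{\Phi+z:\Phi\in\cG,\ z\in\T\}$,
\begin{equation}\label{good}
\lim_{\eps\downarrow0}\ \sup_{\Phi\in\cG^+,\,x\in\T}\dd(\pi_x,\cK_M)=0,\qquad\lim_{\delta\downarrow0}\limsup_{\eps\downarrow0}\sup_{\Phi\in\cG^+,\,x\in\T}N^{-1}\#(\Phi^b_\delta\cap B_1(x))=0 .
\end{equation}
Furthermore, $\sup_{x\in\T}\dd(\pi_x,\cK_{I_0})\to0$ in probability.
\end{lem}

The last statement may fail with a probability that is too large for Lemma \ref{l.conc}. We therefore add a potential that fills the dangerous wells. For $\tau>0$, let
\[
W_\tau[\nu](x):=\min\bigl\{1,\ (\tau^{-1}\dd(\nu_x,\cK_{I_0})-1)_+\bigr\}.
\]

\begin{lem}\label{l.liouville}
There are $\tau>0$ and $C_0\geq1$ with the following property. Let $\rho\in\cK_M$ and $V:=\rho-1+W_\tau[\rho]$. Then $\|V\|_{L^1+L^2}\leq C_0$. Let moreover $m\in[0,3]$, $q\geq0$, and let $0\leq U\in H^1_{loc}\cap L^\infty(\R^d)$ solve
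\[
(-\Delta+V+m)U=mq\qquad\text{in }\R^d .
\]
Then there is $c\geq0$, equal to $q$ if $m>0$, such that
\begin{equation}\label{liouville}
U\leq C_0c,\qquad\Bigl|\fint_QU-c\Bigr|\leq C_0\,c\,K^{-1/2}\quad\text{for every cube $Q$ of side $K\geq1$.}
\end{equation}
\end{lem}

We fix this $\tau$ and set $W:=W_\tau[\pi]$. Adding a point $z$ moves $\pi_x$ by at most $N^{-1}\sum_{z'\in z+L\Z^d}2^{1-|z'-x|}$ in the metric $\dd$. Hence there is a deterministic function $\omega$ on $\T$ with
\begin{equation}\label{DW}
|D_zW(x)|\leq N^{-1}\omega(x-z),\qquad\|\omega\|_1+\|\omega\|_\infty\lesssim1.
\end{equation}
The same observation and Lemma \ref{l.geometry} give
\begin{equation}\label{Wzero}
\P\bigl(W\equiv0,\text{ and }W^+\equiv0\text{ for every added point }z\bigr)\to1 .
\end{equation}

Given configurations in $\cG^+$ and points $x_\eps$, we may translate $x_\eps$ to the origin and extract a subsequence along which \eqref{hyp.hom} holds with some $\rho\in\cK_M$. Then $W\to W_\tau[\rho]$ pointwise. We call this \emph{passing to a local limit at $x_\eps$}, and we write $V=\rho-1+W_\tau[\rho]$ for the limit potential.

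\section{Uniform bounds}\label{s.uniform}

For $m\in[0,3]$, let $\cA_m$ be the self-adjoint operator on $L^2(O)$ with quadratic form
\begin{equation}\label{form}
\int_\T|\nabla\phi|^2+W\phi^2+m\Bigl(\phi-\fint_\T\phi\Bigr)^2,\qquad\phi\in H^1_0(O),
\end{equation}
and let $\Lambda_m$ be its lowest eigenvalue. The parameter $m$ serves for the continuity argument. We will lower it from $3$ to $m_*:=L^{-3}$, where its effect on the spectrum is negligible.

The operator $\cA_m$ is $-\Delta+W+m$ minus an operator with constant kernel $mL^{-d}$. For $m>0$ its semigroup is therefore positivity improving, even if $O$ is disconnected. So $\Lambda_m$ is simple, with an eigenfunction $u=u_m$ that is positive in $O$ and satisfies
\begin{equation}\label{eq.u}
(-\Delta+W+m-\Lambda_m)u=m\quad\text{in }O,\qquad\fint_\T u=1 .
\end{equation}
If $O=\emptyset$, we set $u_m\equiv1$. Eigenvalues of empty sets are $+\infty$.

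For $\phi\in H^1_0(O)$ we write $h:=\phi/u$. Testing \eqref{eq.u} with $\phi^2/u$ for $\phi\in C_0^\infty(O)$, and arguing by density, we obtain
\begin{equation}\label{gs0}
\int|\nabla\phi|^2+(W+m-\Lambda_m)\phi^2=\int_Ou^2|\nabla h|^2+m\,uh^2 .
\end{equation}
Hence the quadratic form of $\cA_m-\Lambda_m$ is
\begin{equation}\label{gs}
\cE(\phi)=\int_Ou^2|\nabla h|^2+m\,u\,(h-\bar h)^2,\qquad\bar h:=\fint_\T uh .
\end{equation}

We call the pair $(\Phi,m)$ \emph{regular} if $\Phi\in\cG^+$, $m\in(0,3]$ and
\begin{equation}\label{regular}
u_m\leq C_1,\qquad\fint_Qu_m\geq\frac18\quad\text{for all }Q\in\cQ_{K_1}.
\end{equation}
Here $K_1$ is the least power of two with $K_1\geq4C_0^2$. The constant $C_1$ depends only on $d$ and $C_0$, and is fixed in the proof of Lemma \ref{l.local}. The goal of this section is:

\begin{lem}\label{l.unif}
There is an event $\cS$, with $\P(\cS^c)\leq n^{-15}$, on which $(\Phi,m_*)$ and all the pairs $(\Phi+z,m_*)$, $z\in\T$, are regular. Furthermore, $\fint_\T|u_{m_*}-1|^2\to0$ in probability.
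\end{lem}

We deduce it from three deterministic lemmas. For a power of two $K\geq1$, let
\[
\theta_K(m):=\max_{Q\in\cQ_K}\Bigl|\fint_Qu_m-1\Bigr| .
\]

\begin{lem}\label{l.local}
We have $\Lambda_m\to1$, uniformly in $\Phi\in\cG^+$ and $m\in[0,3]$. Moreover, for each $K$, all $\eps$ small enough depending on $K$, and all $\Phi\in\cG^+$:
\begin{itemize}
\item[(i)] if $m\in(0,3]$ and $\theta_K(m)\leq\frac12$, then $(\Phi,m)$ is regular;
\item[(ii)] $\theta_K(3)\leq2C_0K^{-1/2}$, and $\theta_K$ is Lipschitz on $[m_*,3]$ with constant $L^{4d}$.
\end{itemize}
\end{lem}

It is essential that the constants in \eqref{regular} do not depend on $K$. For a regular pair and $Q\in\cQ_{K_1}$, let $h_Q:=\int_Qu^2h/\int_Qu^2$. We write $Q\sim Q'$ if the two cubes touch.

\begin{lem}\label{l.poincare}
Let $(\Phi,m)$ be regular. For every $\phi=uh\in H^1_0(O)$,
\begin{equation}\label{poincare}
\sum_{Q\in\cQ_{K_1}}\int_Qu^2(h-h_Q)^2+\sum_{Q\sim Q'}|h_Q-h_{Q'}|^2\lesssim\cE(\phi).
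\end{equation}
If $f\in L^2(O)$ is orthogonal to $u$ and $A:=\max\{\|f\|_1,\|f\|_2\}$, then for all $t>0$
\begin{equation}\label{green}
\|e^{-t(\cA_m-\Lambda_m)}f\|_2\lesssim A\,t^{-d/4},\qquad\|(\cA_m-\Lambda_m)^{-1}f\|_2\lesssim A^{4/d}\|f\|_2^{1-4/d}.
\end{equation}
\end{lem}

\begin{lem}\label{l.addone}
Let $(\Phi,m)$ be regular and $Q\in\cQ_K$ with $K\geq1$. There is a function $\gamma$ on $\T$, with $\|\gamma\|_2+\|\gamma\|_\infty\lesssim K^{-1/2}$, such that
\begin{equation}\label{addone}
|D_z\Lambda_m|\lesssim n^{-1},\qquad\Bigl|D_z\fint_Qu_m\Bigr|\leq N^{-1}\gamma(z)
\end{equation}
whenever $(\Phi+z,m)$ is regular. For $K<1$ the same holds with $K^{-1/2}$ replaced by a constant depending on $K$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l.local}]
\textit{Step 1. (The eigenvalue)} Passing to local limits and using $\|V\|_{L^1+L^2}\leq C_0$, we find that for every $R\geq1$
\[
\limsup_{\eps\downarrow0}\ \sup\Bigl(\pi(Q)+\int_QW\Bigr)\leq R^d+C_0R^{d/2},
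\]
where the supremum is over $\Phi\in\cG^+$ and cubes $Q$ of side $R$. We average over the position of $Q$ and let $R\to\infty$. This gives $\pi(\T)+\int_\T W\leq(1+o(1))L^d$. Inserting $w$, with $\delta=1$, in \eqref{form} and using \eqref{cell}, we get $\Lambda_m\leq1+o(1)$.

For the lower bound it suffices to consider $m=0$, as $\Lambda_m\geq\Lambda_0$. Suppose that $\Lambda_0\to1-s$ along a sequence, with $s\in(0,1]$. Take non-negative ground states of $\cA_0$ with supremum $1$, and pass to a local limit at points where they exceed $\frac12$. By Lemma \ref{l.hom} they converge to a bounded solution $U\geq0$ of $(-\Delta+V+s)U=0$. By \eqref{sub}, $U\not\equiv0$. This contradicts Lemma \ref{l.liouville} with $q=0$.

\smallskip

\textit{Step 2. (Proof of (i))} Consider any sequence $\eps\downarrow0$ of pairs with $\Phi\in\cG^+$ and $\theta_K(m)\leq\frac12$, and any points $x_\eps$. We may assume that $m$ converges. By \eqref{sub}, $u_m$ is bounded by a constant depending on $K$. In a local limit at $x_\eps$, Lemma \ref{l.hom} and Step 1 yield a bounded solution $U\geq0$ of
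\begin{equation}\label{eq.U}
(-\Delta+V+m)U=m\qquad\text{in }\R^d .
\end{equation}
The averages of $U$ over the cubes of a grid of side $K$ lie in $[\frac12,\frac32]$. Using \eqref{liouville} on large unions of these cubes, we find $c\in[\frac12,\frac32]$. Hence $U\leq\frac32C_0$, and $U$ has average at least $\frac14$ on every cube of side $K_1$. By \eqref{sub} and the convergence in $L^2_{loc}$, we also get $\limsup u_m(x_\eps)\leq C(d)C_0$. We set $C_1:=C(d)C_0+1$. Since the sequence and the points were arbitrary, $(i)$ follows by contradiction.

\smallskip

\textit{Step 3. (Proof of (ii))} Since $\Lambda_3\leq2$, the maximum principle gives $u_3\leq3$. Every local limit of $u_3$ solves \eqref{eq.U} with $m=3$, so that $c=1$ in \eqref{liouville}. This gives the bound on $\theta_K(3)$.

By \eqref{sub} and \eqref{eq.u} we always have $\|u\|_\infty+\|u\|_2\lesssim L^d$. For $\phi\perp u$, \eqref{gs} yields
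\[
\|\phi\|_2^2\leq\int u^2(h-\bar h)^2\leq m^{-1}\|u\|_\infty\,\cE(\phi).
\]
For $m\geq m_*$ the spectral gap of $\cA_m$ is thus $\gtrsim L^{-d-3}$. Since $\|\partial_m\cA_m\|\leq1$, the function $\hat u:=u/\|u\|_2$ satisfies $\|\partial_m\hat u\|_2\lesssim L^{d+3}$. As $u=\hat u/\fint_\T\hat u$, we conclude that $\|\partial_mu\|_1\leq2\|u\|_2\|\partial_m\hat u\|_1\lesssim L^{5d/2+3}$, which is less than $L^{4d}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.poincare}]
\textit{Step 1. (A local inequality)} For a cube $B$, set
\[
\Osc(B):=\inf_{c\in\R}\int_Bu^2(h-c)^2,\qquad e(B):=\int_{B\cap O}u^2|\nabla h|^2+m\,uh^2 .
\]
We claim that for each $\eta>0$ there is $C_\eta$ such that, for small $\eps$, all regular pairs, all $\phi$ and all $Q\in\cQ_{K_1}$,
\begin{equation}\label{local.poincare}
\Osc(3Q)\leq C_\eta\,e(5Q)+\eta\Osc(5Q).
\end{equation}
Suppose not, and take counterexamples with $\eps\downarrow0$ and constants tending to infinity. We subtract from $h$ its mean $c$ over $5Q$ for the weight $u^2$. By \eqref{regular} we have $mc^2\lesssim e(5Q)$, so this increases $e(5Q)$ by at most a constant factor. After normalization,
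\[
\int_{5Q}\phi^2=1,\qquad e(5Q)\to0,\qquad\Osc(3Q)\geq\eta .
\]
Applying \eqref{gs0} to $\phi$ times a cut-off function shows that $\phi$ is bounded in $H^1(4Q)$. We pass to a local limit at the centre of $Q$. Then $\phi\to\phi_\infty$ and $u\to U$, strongly in $L^2(4Q)$ and weakly in $H^1(4Q)$. Here $U$ solves \eqref{eq.U} and $\fint_QU\geq\frac18$. Since $u\nabla\phi-\phi\nabla u=u^2\nabla h\to0$ in $L^2(4Q)$, we obtain
\begin{equation}\label{wronskian}
U\nabla\phi_\infty=\phi_\infty\nabla U\qquad\text{in }4Q.
\end{equation}

We test \eqref{eq.U} with $\chi^2/(U+t)$, where $\chi$ is a cut-off function and $t>0$. As $V\in L^1_{loc}$, this bounds $\nabla\log(U+t)$ in $L^2(4Q)$ uniformly in $t$. Since $U\not\equiv0$ in $Q$, Poincar\'e's inequality gives $U>0$ almost everywhere in $4Q$, and $\nabla U/U\in L^2(4Q)$. By \eqref{wronskian},
\[
\nabla\arctan\frac{\phi_\infty}{U+t}=\frac{t\,\phi_\infty}{(U+t)^2+\phi_\infty^2}\,\frac{\nabla U}U .
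\]
The right-hand side tends to zero in $L^2(4Q)$ as $t\downarrow0$, by dominated convergence. Hence $\phi_\infty=c'U$ for a constant $c'$. Then $\Osc(3Q)\leq\int_{3Q}(\phi-c'u)^2\to0$, a contradiction.

\smallskip

\textit{Step 2. (Proof of \eqref{poincare})} Both sides are unchanged if a constant is added to $h$. We may thus assume that $\bar h=0$, so that $\sum_Qe(5Q)\lesssim\cE(\phi)$. By \eqref{regular}, all the masses $\int_Qu^2$ are comparable to $1$. By the triangle inequality, both $\sum_Q\Osc(3Q)$ and $\sum_Q\Osc(5Q)$ are then comparable to the left-hand side of \eqref{poincare}. We sum \eqref{local.poincare} over $Q$ and choose $\eta$ small enough to absorb the last term.

\smallskip

\textit{Step 3. (Proof of \eqref{green})} We combine \eqref{poincare} with the discrete Poincar\'e inequality for $(h_Q)$ in each cube of $\cQ_R$, where $K_1\leq R\leq L$. This gives
\begin{equation}\label{nash}
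\|\phi\|_2^2\lesssim R^2\cE(\phi)+R^{-d}\Bigl(\int u|\phi|\Bigr)^2 .
\end{equation}
If $\phi\perp u$, then $\|\phi\|_2^2=\inf_c\int u^2(h-c)^2$, and the same argument gives $\|\phi\|_2^2\lesssim L^2\cE(\phi)$. For such $\phi$, \eqref{nash} therefore holds for all real $R\geq1$.

Let $\phi_t:=e^{-t(\cA_m-\Lambda_m)}f$ and $y(t):=\|\phi_t\|_2^2\leq\|f\|_2^2\leq A^2$. The semigroup is symmetric, preserves positivity and fixes $u$. Hence $\phi_t\perp u$ and $\int u|\phi_t|\leq\int u|f|\lesssim A$. Choosing $R=(CA^2/y)^{1/d}$ in \eqref{nash}, with $C$ large, we get
\[
-y'=2\cE(\phi_t)\gtrsim A^{-4/d}y^{1+2/d}.
\]
This implies the first bound in \eqref{green}. The second follows by integrating $\min\{\|f\|_2,At^{-d/4}\}$ over $t>0$, which is possible because $d\geq5$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.addone}]
We drop the index $m$. Let $\chi$ be a cut-off function for $B_a(z)$ in $B_{2a}(z)$, with $|\nabla\chi|\lesssim a^{-1}$. Note that $\|u\|_2^2,\|u^+\|_2^2\geq L^d$.

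Using $u^+$ as a trial function for $\Lambda$, we get $\Lambda-\Lambda^+\lesssim n^{-1}$ from \eqref{DW}. By \eqref{gs}, $\cE((1-\chi)u)=\cE(\chi u)\lesssim a^{d-2}\lesssim N^{-1}$. Using $(1-\chi)u$ as a trial function for $\Lambda^+$, and \eqref{DW} again, we get $\Lambda^+-\Lambda\lesssim n^{-1}$.

For the second estimate, let $f:=|Q|^{-1}\1_Q-L^{-d}\fint_Qu$. Then
\[
\int fu=0,\qquad\int fu^+=D_z\fint_Qu,\qquad\|f\|_1\lesssim1,\qquad\|f\|_2\lesssim K^{-d/2}.
\]
Let $g:=(\cA-\Lambda)^{-1}(f\1_O)$, which does not depend on $z$. For $K\geq1$, \eqref{green} gives $\|g\|_2\lesssim K^{2-d/2}\leq K^{-1/2}$. In $O$ we have $(-\Delta+W+m-\Lambda)g=f+m\fint_\T g$. By \eqref{sub}, both $|g|$ and $|\Delta g|$ are thus bounded on $B_{1/2}(z)\cap O$ by a multiple of
\[
g^*(z):=\|g\|_{L^2(B_1(z))}+\sup_{B_1(z)}|f|+L^{-d/2}\|g\|_2 .
\]

We regard $\cE$ and $\cE^+$ as bilinear forms on $H^1(\T)$, through the expression \eqref{form}. Since $(1-\chi)g\in H^1_0(O^+)$, we have $\cE^+((1-\chi)g,u^+)=0$. Therefore
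\[
\int fu^+=\cE(g,u^+)=\cE^+(\chi g,u^+)+\int(W-W^+)gu^++(\Lambda^+-\Lambda)\int gu^+ .
\]
Caccioppoli's inequality in $B_{4a}(z)$ gives $\|\nabla u^+\|_{L^2(B_{2a}(z))}\lesssim a^{d/2-1}$ and $\|\nabla(\chi g)\|_2\lesssim a^{d/2-1}g^*(z)$. So the first term is $\lesssim N^{-1}g^*(z)$. The second is $\lesssim N^{-1}\int\omega(x-z)|g(x)|\,dx$ by \eqref{DW}. The third is $\lesssim n^{-1}L^{d/2}\|g\|_2\leq N^{-1}g^*(z)$.

We may thus take $\gamma(z):=C\bigl(g^*(z)+\int\omega(x-z)|g(x)|\,dx\bigr)$. Its norms are bounded as claimed by Fubini's theorem and Young's inequality. The argument for $K<1$ is the same.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.unif}]
Let $K$ be a large power of two, independent of $\eps$, to be fixed in Step 3. We write $\theta=\theta_K$, and we may assume that $\theta(3)\leq\frac1{16}$ on $\cG^+$.

\smallskip

\textit{Step 1. (Stability under the addition of a point)} Let $\Phi\in\cG$, $z\in\T$ and $\bar m\in[m_*,3]$. We claim that
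\begin{equation}\label{stability}
\text{if one of $\theta,\theta^+$ is at most $\tfrac25$ on $[\bar m,3]$, then both are at most $\tfrac12$ on $[\bar m,3]$.}
\end{equation}
Both functions are continuous and at most $\frac1{16}$ at $m=3$. Wherever both are at most $\frac12$, Lemmas \ref{l.local} and \ref{l.addone} give $|\theta-\theta^+|\lesssim N^{-1}$. So neither can reach $\frac12$ as $m$ decreases from $3$ to $\bar m$.

\smallskip

\textit{Step 2. (A truncated functional)} Let $\mathcal M\subset[m_*,3]$ be a grid that contains the endpoints, has mesh at most $L^{-5d}$, and has at most $4L^{5d}$ points. On $\cG^+$, $\theta$ varies by at most $L^{-d}$ between consecutive points. Set $X_{m,Q}:=\fint_Qu_m-1$ and $p:=700I_*N$. For $\bar m\in\mathcal M$, define
\[
\Theta_{\bar m}:=\frac1p\log\sum_{m\in\mathcal M,\ m\geq\bar m}\ \sum_{Q\in\cQ_K}\bigl(e^{pX_{m,Q}}+e^{-pX_{m,Q}}\bigr).
\]
There are at most $n^7\leq e^{7I_*N}$ exponentials. Hence
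\begin{equation}\label{softmax}
0\leq\Theta_{\bar m}-\max_{m\in\mathcal M,\ m\geq\bar m}\theta(m)\leq\tfrac1{100}.
\end{equation}
Let $\Psi:\R\to[0,1]$ be a fixed Lipschitz function, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac13,\infty)$. We set
\[
F_{\bar m,Q}:=\Psi(\Theta_{\bar m})X_{\bar m,Q},\qquad Q\in\cQ_K .
\]
Then $|F_{\bar m,Q}|\leq1$. By translation invariance, $\E F_{\bar m,Q}$ does not depend on $Q$. Since $\sum_QX_{\bar m,Q}=0$, it follows that $\E F_{\bar m,Q}=0$.

We claim that, on $\cG$,
\begin{equation}\label{DF}
\|ND_zF_{\bar m,Q}\|_{L^2(dz)}+\|ND_zF_{\bar m,Q}\|_{L^\infty(dz)}\lesssim K^{-1/2}.
\end{equation}
Let $z$ be such that $D_zF_{\bar m,Q}\neq0$. Then $\Theta_{\bar m}<\frac13$ for one of the configurations $\Phi$, $\Phi+z$. By \eqref{softmax}, \eqref{stability} and Lemma \ref{l.local}, both are regular for all $m\in[\bar m,3]$. Lemma \ref{l.addone} gives $N|D_zX_{m,Q'}|\leq\gamma_{m,Q'}(z)$ for these $m$ and all $Q'\in\cQ_K$. In particular, $p|D_zX_{m,Q'}|\lesssim1$.

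Let $\alpha_{m,Q'}$ be the probability weights proportional to $\cosh(pX_{m,Q'}(\Phi))$. They do not depend on $z$. Along the segment from $X(\Phi)$ to $X(\Phi+z)$, the corresponding weights change by bounded factors. The mean value theorem thus gives
\[
N|D_z\Theta_{\bar m}|\lesssim\sum_{m,Q'}\alpha_{m,Q'}\,\gamma_{m,Q'}(z).
\]
Since $|D_zF_{\bar m,Q}|\lesssim|D_zX_{\bar m,Q}|+|D_z\Theta_{\bar m}|$, the claim \eqref{DF} follows from the triangle inequality.

\smallskip

\textit{Step 3. (Closing the bootstrap)} By Lemma \ref{l.conc} and \eqref{DF},
\[
\P\bigl(|F_{\bar m,Q}|\geq\tfrac1{10}\bigr)\lesssim e^{-cN\sqrt K}+n^{-24},
\]
with $c>0$ independent of $K$. We fix $K$ so large that $c\sqrt K\geq24I_*$. By \eqref{cases}, the first term is then at most $n^{-24}$. Let $\cS$ be the event that $\Phi\in\cG$ and $|F_{\bar m,Q}|<\frac1{10}$ for all $\bar m$ and $Q$. There are at most $4n^6$ such pairs, so $\P(\cS^c)\leq n^{-15}$.

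On $\cS$ we have $\theta<\frac18$ on $[m_*,3]$. Otherwise, let $m$ be the largest value with $\theta(m)=\frac18$, and let $\bar m$ be the least grid point with $\bar m\geq m$. Then $\Psi(\Theta_{\bar m})=1$ by \eqref{softmax}, and $\theta(\bar m)\geq\frac1{10}$. This contradicts the definition of $\cS$. The first assertion of the lemma now follows from \eqref{stability} and Lemma \ref{l.local}.

\smallskip

\textit{Step 4. (Convergence to $1$)} Let $u=u_{m_*}$, and let $Q\in\cQ_s$ with $s<1$ fixed. The variable $\fint_Qu$ has mean $1$ by stationarity, and is bounded by $s^{-d}L^d$. By \eqref{poisson} and Lemma \ref{l.addone}, its variance is at most $C(s)(N^{-1}+n^3\P(\cS^c))$, which tends to zero. On $\cS$ we have $\fint_\T|\nabla u|^2\leq\Lambda_{m_*}\fint_\T u^2\lesssim1$. Poincar\'e's inequality in the cubes of $\cQ_s$ then gives
\[
\limsup_{\eps\downarrow0}\E\Bigl[\1_\cS\fint_\T|u-1|^2\Bigr]\lesssim s^2 .
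\]
We conclude by letting $s\downarrow0$.
\end{proof}

\section{Proof of Theorem \ref{t.main}, $(a)$}\label{s.a}

In this section $m=m_*$, $u=u_{m_*}$ and $\Lambda=\Lambda_{m_*}$. Let $\ell_k$ and $\phi_k$ be the Dirichlet eigenvalues and orthonormal eigenfunctions of $-\Delta+W$ in $\sigma D\cap O$. When $W\equiv0$, we have
\begin{equation}\label{scaling}
\lambda_k^\eps=\sigma^2\ell_k,\qquad\varphi_k^\eps=\sigma^{d/2}\phi_k(\sigma\,\cdot).
\end{equation}

\begin{lem}\label{l.spectrum}
Let $(\Phi,m_*)$ be regular. Then $\ell_k-\Lambda\lesssim L^{-2}$ and $\|\phi_k\|_\infty\lesssim L^{-d/2}$. If moreover $\fint_\T|u-1|^2\to0$ along a sequence $\eps\downarrow0$, then $\sigma^2(\ell_k-\Lambda)\to\lambda_k$, and the $L^2(D)$-distance from $\sigma^{d/2}\phi_k(\sigma\,\cdot)$ to the eigenspace of $\lambda_k$ tends to zero.
\end{lem}

\begin{lem}\label{l.linear}
If $\lambda_k$ is simple, then, with $\varphi_k$ extended by zero,
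\[
\Var\Bigl(\min\{\ell_k,2\}-\eps^d\sum_{z\in\Phi}\varphi_k^2(z/\sigma)\Bigr)=o(\eps^d).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{t.main}, $(a)$]
Set $E_\eps:=\sigma^2\,\E[\min\{\Lambda,2\}]$. By Lemma \ref{l.local}, $E_\eps=(1+o(1))\sigma^2$. By \eqref{poisson} and Lemmas \ref{l.unif} and \ref{l.addone},
\[
\Var\bigl(\sigma^2\min\{\Lambda,2\}\bigr)\lesssim\sigma^4\bigl(n^{-1}+n\,\P(\cS^c)\bigr)\lesssim N^{-1}L^{4-d}\to0 .
\]
Hence $\sigma^2\Lambda-E_\eps\to0$ in probability. By Lemma \ref{l.unif} and \eqref{Wzero}, there are events of probability tending to one on which $(\Phi,m_*)$ is regular, $W\equiv0$, and $\fint_\T|u-1|^2$ tends to zero uniformly. Lemma \ref{l.spectrum} applies to every sequence of configurations taken from these events. Together with \eqref{scaling}, this proves \eqref{deloc}.

By Lemma \ref{l.linear} and \eqref{scaling}, for each $k\in J$ the variable $\sigma^{-2}\eps^{-d/2}\lambda_k^\eps$ differs from
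\[
\eps^{d/2}\Bigl(\sum_{z\in\Phi_0}\varphi_k^2(\eps z)-\eps^{-d}\Bigr)
\]
by a deterministic constant and a term that vanishes in probability. The functions $\varphi_k$ are bounded. By the central limit theorem for Poisson sums, these variables converge jointly to the Gaussian vector of the statement. Each of its components has $0$ as its only median. The constants may therefore be replaced by medians, which proves \eqref{clt}.
\end{proof}

\subsection{Proof of Lemmas \ref{l.spectrum} and \ref{l.linear}}

\begin{proof}[Proof of Lemma \ref{l.spectrum}]
By \eqref{form}, for every $\phi\in H^1_0(\sigma D\cap O)$ we have
\begin{equation}\label{compare}
0\leq\cE(\phi)-\int\bigl(|\nabla\phi|^2+(W-\Lambda)\phi^2\bigr)\leq L^{-3}\|\phi\|_2^2 .
\end{equation}

\textit{Step 1. (Bounds)} Fix $k$ non-zero functions $\psi_i\in C_0^\infty(D)$ with disjoint supports. By \eqref{gs} and \eqref{regular}, the functions $u\,\psi_i(\cdot/\sigma)$ have energy $\cE\lesssim L^{d-2}$ and squared norm $\gtrsim L^d$. Thus $\ell_k-\Lambda\lesssim L^{-2}$.

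By domain monotonicity, the semigroup of $-\Delta+W+m$ in $\sigma D\cap O$ is dominated by that of $\cA_m$. Taking $t=L^2$, we obtain $|\phi_k|\lesssim e^{-t(\cA_m-\Lambda)}|\phi_k|$. For a unit ball $B$, write $\1_{B\cap O}=cu+f$ with $f\perp u$. Then $c\lesssim L^{-d}$ and $\|f\|_1+\|f\|_2\lesssim1$. By \eqref{green},
\[
\int_B|\phi_k|\lesssim\|e^{-t(\cA_m-\Lambda)}\1_{B\cap O}\|_2\lesssim L^{-d/2}.
\]
The bound on $\|\phi_k\|_\infty$ follows from \eqref{sub}.

\smallskip

\textit{Step 2. (Decomposition)} Let $\{\chi_Q\}_{Q\in\cQ_{K_1}}$ be a smooth partition of unity, with $\chi_Q$ supported in $3Q$ and $|\nabla\chi_Q|\lesssim1$. For $\phi=uh\in H^1_0(\sigma D\cap O)$, set
\[
\tilde h:=\sum_Qh_Q\chi_Q,\qquad\zeta:=\phi-u\tilde h\in H^1_0(O).
\]
Both functions vanish outside a neighbourhood of $\sigma D$ of bounded width. We have $\|\tilde h\|_2\lesssim\|\phi\|_2$ and, by \eqref{poincare}, $\|\nabla\tilde h\|_2^2+\|\zeta\|_2^2\lesssim\cE(\phi)$. Moreover,
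\[
\|\nabla\zeta\|_2^2\leq\cE(\zeta)+2\|\zeta\|_2^2\leq2\cE(\phi)+2\cE(u\tilde h)+2\|\zeta\|_2^2 .
\]
Estimating $\cE(u\tilde h)$ by \eqref{gs}, we arrive at
\begin{equation}\label{decomposition}
\|\nabla\tilde h\|_2^2+\|\zeta\|_2^2+\|\nabla\zeta\|_2^2\lesssim\cE(\phi)+L^{-3}\|\phi\|_2^2 .
\end{equation}

\smallskip

\textit{Step 3. (Convergence of the forms)} We undo the dilation and keep the same names for the functions. Then $\sigma^2(\ell_k-\Lambda)$ are the eigenvalues of the form
\[
q_\eps(\phi):=\int|\nabla\phi|^2+\sigma^2(W-\Lambda)\phi^2,\qquad\phi\in H^1_0(D^\eps).
\]
The function $u$ is bounded and tends to $1$ in $L^2$. Since $\sigma^2L^{-3}\to0$, \eqref{gs} and \eqref{compare} show that
\begin{equation}\label{limsup}
u\psi\to\psi\ \text{ in }L^2,\qquad q_\eps(u\psi)\to\int|\nabla\psi|^2\qquad\text{for every }\psi\in C^\infty_0(D).
\end{equation}

Conversely, let $\phi=\phi_\eps$ be a sequence with $\|\phi\|_2$ and $q_\eps(\phi)$ bounded. In the present variables, \eqref{decomposition} says that $\tilde h$ is bounded in $H^1$, that $\nabla\zeta$ is bounded in $L^2$, and that $\|\zeta\|_2\lesssim\sigma^{-1}$. Along a subsequence, $\tilde h\to h_\infty$ weakly in $H^1$ and strongly in $L^2$. Hence $\phi\to h_\infty$ in $L^2$. The limit vanishes outside the Lipschitz domain $D$, so $h_\infty\in H^1_0(D)$. Furthermore,
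\[
u^2\nabla h=u^2\nabla\tilde h+u\nabla\zeta-\zeta\nabla u=u^2\nabla\tilde h+2(u-1)\nabla\zeta+\nabla\bigl((2-u)\zeta\bigr),
\]
and the right-hand side converges to $\nabla h_\infty$ in the sense of distributions. For every vector field $X\in C_0^\infty(D;\R^d)$, \eqref{gs} and \eqref{compare} give
\[
q_\eps(\phi)+o(1)\geq\int u^2|\nabla h|^2\geq\int2u^2\nabla h\cdot X-u^2|X|^2\ \longrightarrow\ \int2\nabla h_\infty\cdot X-|X|^2 .
\]
Therefore
\begin{equation}\label{liminf}
\liminf_{\eps\downarrow0}q_\eps(\phi)\geq\int|\nabla h_\infty|^2 .
\end{equation}

By \eqref{limsup} and the min-max principle, $\limsup\sigma^2(\ell_k-\Lambda)\leq\lambda_k$. The first $k$ normalized eigenfunctions thus converge in $L^2$, along subsequences, to orthonormal functions $h_1,\dots,h_k\in H^1_0(D)$. Applying \eqref{liminf} to their linear combinations gives $\liminf\sigma^2(\ell_k-\Lambda)\geq\lambda_k$. Finally, $\int|\nabla h_j|^2\leq\lambda_j$ for each $j$. By induction on $j$, each $h_j$ is an eigenfunction for $\lambda_j$.
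\end{proof}

\begin{proof}[Proof of Lemma \ref{l.linear}]
Let $Y(z):=\eps^{-d}D_z\min\{\ell_k,2\}-\varphi_k^2(z/\sigma)$. By \eqref{poisson}, it suffices to show that $\fint_\T\E[Y(z)^2]\,dz\to0$.

\smallskip

\textit{Step 1. (Boundedness)} We claim that $|Y(z)|\lesssim1$ on $\cS$. There, the bounds of Lemma \ref{l.spectrum} hold for both $\Phi$ and $\Phi+z$; in particular $\ell_k,\ell_k^+\leq2$. The trial space $\mathrm{span}\{\phi_1^+,\dots,\phi_k^+\}$ and \eqref{DW} give $\ell_k-\ell_k^+\lesssim n^{-1}$.

Conversely, let $\phi$ be a unit vector in $\mathrm{span}\{\phi_1,\dots,\phi_k\}$, and let $\phi':=(-\Delta+W-\ell_k)\phi$, which lies in the same span. Then $\int\phi\phi'\leq0$ and $|\phi|+|\phi'|\lesssim L^{-d/2}$. By \eqref{cell} with $\delta=1$,
\[
\int|\nabla(w_z\phi)|^2+(W-\ell_k)(w_z\phi)^2=\int|\nabla w_z|^2\phi^2+\int w_z^2\phi\phi'\lesssim n^{-1}.
\]
Since $\|w_z\phi\|_2\geq\frac12$, this and \eqref{DW} give $\ell_k^+-\ell_k\lesssim n^{-1}$. The claim follows.

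Outside $\cS$ we have $|Y|\lesssim n$, and $n^2\P(\cS^c)\to0$. It thus remains to show that $Y(z)\to0$ in probability when $z$ is uniformly distributed on $\T$ and independent of $\Phi$.

\smallskip

\textit{Step 2. (The eigenfunctions near $z$)} Fix $\delta\in(0,1]$. Write $v:=\sigma^{d/2}\phi_k$ and $\varphi:=\varphi_k(\cdot/\sigma)$, with the sign of $v$ chosen so that $\int v\varphi\geq0$. Since $\lambda_k$ is simple, Lemmas \ref{l.unif} and \ref{l.spectrum} and bounded convergence give $\E\fint_\T|v-\varphi|^2\to0$. Let
\[
R(\Phi,z):=\fint_{B_{2r}(z)}|v-\varphi|^2 .
\]
By Fubini's theorem, $\E[R(\Phi,z)]\to0$. The balls $B_{2r}$ around good centres are disjoint. Mecke's formula therefore gives
\[
\E\bigl[\1_{\{\dist(z,\Phi)>4r\}}R(\Phi+z,z)\bigr]=\frac1n\,\E\Bigl[\sum_{y\in\Phi\setminus\Phi^b_\delta}R(\Phi,y)\Bigr]\lesssim\delta^{-d}\,\E\fint_\T|v-\varphi|^2\to0 .
\]
Hence, outside an event of probability at most $C\delta^d+o(1)$, all of the following hold:
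\begin{itemize}
\item $\Phi\in\cS$ and $W\equiv W^+\equiv0$;
\item $\dist(z,\Phi)>4r$ and $\dist(z,\partial(\sigma D))>1$;
\item $R(\Phi,z)$, $R(\Phi+z,z)$, $\fint_\T|v-\varphi|^2$ and $\fint_\T|v^+-\varphi|^2$ are $o(1)$.
\end{itemize}
For the last quantity we used Mecke's formula once more. We now work on this event.

If $z\notin\sigma D$, then $Y(z)=0$. Let $z\in\sigma D$. Then $|\Delta v|\lesssim1$ in $B_{2r}(z)$, and $|\Delta v^+|\lesssim1$ in $B_{2r}(z)\setminus\overline{B_a(z)}$. Interior estimates and the uniform continuity of $\varphi_k$ give
\begin{equation}\label{interior}
\sup_{B_r(z)}\bigl(|v-\varphi(z)|+r|\nabla v|\bigr)+\sup_{\partial B_r(z)}|v^+-\varphi(z)|=o(1).
\end{equation}

\smallskip

\textit{Step 3. (Conclusion)} We test the equation for $v^+$ with $w_zv$, test the equation for $v$ with $w_zv^+$, and subtract. By \eqref{cell},
\[
(\ell_k^+-\ell_k)\int w_zvv^+=c_r\fint_{\partial B_r(z)}vv^+-2\int v^+\nabla w_z\cdot\nabla v .
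\]
The integral on the left is $(1+o(1))\sigma^d$. By \eqref{cell} and \eqref{interior}, the right-hand side is $N^{-1}(\varphi(z)^2+o(1))$. Since $N\sigma^d=\eps^{-d}$, we get $Y(z)=o(1)$. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{t.main}, $(b)$}\label{s.b}

We work in the dilated variables, without the potential $W$.

\begin{proof}[Proof of Theorem \ref{t.main}, $(b)$]
\textit{Step 1. (Low eigenvalues)} By \eqref{Istar}, there are $\rho$ with $I(\rho)<I_2$, a function $\psi\in C_0^\infty(\R^d)$ with $\|\psi\|_2=1$, and $c>0$, such that $\int|\nabla\psi|^2+\rho\psi^2<1-2c$. Let $B$ be a closed ball containing the $1$-neighbourhood of the support of $\psi$. The set of measures
\[
\mathcal U:=\Bigl\{\nu\ :\ \int|\nabla\psi|^2+\int\psi^2d\nu<1-2c,\quad\nu(B)<1+\int_B\rho\Bigr\}
\]
is open and contains $\rho$.

The domain $\sigma D$ contains at least $c'\sigma^d$ disjoint translates $x+B$, for some $c'>0$. The events $\{\pi_x\in\mathcal U\}$ are independent, and each has probability at least $e^{-N(I(\rho)+o(1))}$. By \eqref{cases}, with probability tending to one, at least $k$ of them occur. If $\pi_x\in\mathcal U$, then by \eqref{cell} with $\delta=1$ the function $\phi:=w\,\psi(\cdot-x)$ satisfies
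\[
\|\phi\|_2=1+o(1),\qquad\int|\nabla\phi|^2\leq\int|\nabla\psi|^2+\int\psi^2d\pi_x+o(1)\leq1-2c+o(1).
\]
These functions belong to $H^1_0(\sigma D^\eps)$ and have disjoint supports. Hence $\lambda_k^\eps\leq(1-c)\sigma^2$.

\smallskip

\textit{Step 2. (Typical cubes)} Fix $R\geq1$. Call an open cube $Q$ of side $R$ \emph{typical} if the principal Dirichlet eigenvalue of $Q\setminus H$ is at least $1-\frac c2$. We claim that a given cube is typical with probability tending to one.

Suppose not. By the law of large numbers, estimate \eqref{pairs} below and a diagonal argument, we can then select configurations that satisfy \eqref{hyp.hom} with $\rho\equiv1$ and for which $Q$ is not typical. Their normalized ground states are bounded in $H^1_0(Q)$ and, by \eqref{sub}, in $L^\infty$. By Lemma \ref{l.hom}, a subsequence converges to a non-zero $U\in H^1_0(Q)$ with $-\Delta U+U=\ell U$ and $\ell<1$. This is impossible.

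\smallskip

\textit{Step 3. (Concentration)} Choose functions $\chi_j$, supported in cubes $Q_j$ of side $R$ with bounded overlap, such that $\sum_j\chi_j^2=1$ and $\sum_j|\nabla\chi_j|^2\lesssim R^{-2}$. Let $Z$ be the union of the cubes $Q_j$ that meet $\sigma D$ and are not typical. By Step 2, $\E|Z|=o(\sigma^d)$.

Let $\phi$ be a normalized eigenfunction in $\sigma D^\eps$ with eigenvalue $\ell\leq1-c$. If $Q_j$ is typical, then
\[
\bigl(1-\tfrac c2\bigr)\int\chi_j^2\phi^2\leq\int|\nabla(\chi_j\phi)|^2=\ell\int\chi_j^2\phi^2+\int|\nabla\chi_j|^2\phi^2 .
\]
Summing over the typical cubes gives $\int_{\sigma D\setminus Z}\phi^2\lesssim c^{-1}R^{-2}$. By the Cauchy--Schwarz inequality, on the event of Step 1,
\[
\|\varphi_k^\eps\|_{L^1(D)}\lesssim(\sigma^{-d}|Z|)^{1/2}+c^{-1/2}R^{-1}.
\]
We let $\eps\downarrow0$ and then $R\to\infty$.
\end{proof}

\section{Appendix}\label{s.appendix}

\begin{proof}[Proof of Lemma \ref{l.conc}]
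We attach to the points independent uniform times in $[0,1]$, and let $(\mathcal F_s)$ be the resulting filtration. By the Clark--Ocone formula \cite{LP2}, $F-\E F$ is the integral of $\E[D_zF\,|\,\mathcal F_{s-}]$ against the compensated Poisson measure on $[0,1]\times\T$. Writing $D_zF=\1_\cG D_zF+\1_{\cG^c}D_zF$, we split it as $M_1+M_2$.

The first term is the final value of a martingale with jumps at most $\vartheta/N$. By Jensen's inequality, its predictable quadratic variation is at most $\vartheta^2/N$. Bernstein's inequality for martingales \cite{DvZ} gives
\[
\P(|M_1|\geq t)\leq2\exp\Bigl(-\frac{Nt^2}{2\vartheta^2+2\vartheta t}\Bigr)\leq2e^{-Nt^2/(4\vartheta)}.
\]
By It\^o's isometry, $\E[M_2^2]\leq4n\,\P(\cG^c)$. We conclude by Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.hom}]
This is the argument of \cite{CM,GHV,G}, with a variable density. By Caccioppoli's inequality, $v_\eps$ is bounded in $H^1_{loc}(\Omega)$, which gives the convergent subsequence. Fix $\psi\in C_0^\infty(\Omega)$ and $\delta\in(0,1]$. Let $B_R$ contain the $1$-neighbourhood of the support of $\psi$, and let $\beta(\delta):=\limsup_\eps N^{-1}\#(\Phi^b_\delta\cap B_R)$. Testing the equation with $w\psi$ gives
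\begin{equation}\label{tested}
\int w\nabla v_\eps\cdot\nabla\psi-\int v_\eps\nabla w\cdot\nabla\psi+\int\nabla w\cdot\nabla(v_\eps\psi)=\int f_\eps w\psi .
\end{equation}
By \eqref{cell}, $w\to1$ and $\nabla w\to0$ in $L^1_{loc}$, and $0\leq w\leq1$. The first term thus tends to $\int\nabla U\cdot\nabla\psi$, the second to zero, and the right-hand side to $\int f\psi$.

We turn to the third term. If $z$ is good, the ball $B_r(z)$ is disjoint from the corresponding balls of all other centres. By the Cauchy--Schwarz inequality and $|\nabla w|^2\leq\sum_z|\nabla w_z|^2$, the balls around the bad centres contribute at most $C\beta(\delta)^{1/2}$ in the limit. By \eqref{cell}, the good centres contribute
\[
c_r\sum_{z\text{ good}}\fint_{\partial B_r(z)}v_\eps\psi=\int\rho^\delta_\eps\,v_\eps\psi+O\bigl(\delta^{-d}r\|\nabla(v_\eps\psi)\|_1\bigr),\qquad\rho_\eps^\delta:=\frac{c_r}{|B_r|}\sum_{z\text{ good}}\1_{B_r(z)} .
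\]
Here we used that $|\fint_{\partial B_r}v-\fint_{B_r}v|\lesssim r\fint_{B_r}|\nabla v|$.

Since $\rho_\eps^\delta\lesssim\delta^{-d}$, a further subsequence converges weakly-$*$ to some $\rho^\delta$, and $\int\rho_\eps^\delta v_\eps\psi\to\int\rho^\delta U\psi$. By \eqref{hyp.hom}, $\rho^\delta\leq\rho$ and $\int_{B_R}(\rho-\rho^\delta)\leq\beta(\delta)$. As $U$ is bounded, \eqref{tested} yields
\[
\Bigl|\int\nabla U\cdot\nabla\psi+\rho U\psi-f\psi\Bigr|\leq C\bigl(\beta(\delta)^{1/2}+\beta(\delta)\bigr),
\]
with $C$ independent of $\delta$. We let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.geometry}]
\textit{Step 1. (Clusters)} We claim that for all $t,s>0$ there is $\delta>0$ such that, for every unit cube $Q$ and small $\eps$,
\begin{equation}\label{pairs}
\P\bigl(\#(\Phi^b_\delta\cap Q)\geq tN\bigr)\leq e^{-sN}.
\end{equation}
This step uses only \eqref{regime}. For $A=A(s)$ large, $3Q$ contains more than $AN$ points with probability at most $e^{-2sN}$. We condition on the number of points in $3Q$, assumed to be at most $AN$, and place them one at a time. Call a point \emph{late} if it falls within distance $4r$ of an earlier one. Given the previous points, this has probability at most $CA\delta^d$.

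The points that are not late are at mutual distance larger than $4r$. Every bad point of $Q$ lies within $4r$ of a late point. Hence the number of bad points in $Q$ is at most $C$ times the number of late points. The probability in \eqref{pairs} is thus at most $e^{-2sN}+2^{AN}(CA\delta^d)^{tN/C}$, and we choose $\delta$ small.

\smallskip

\textit{Step 2. (Densities)} For $t,s>0$, the set of measures $\nu$ with $\sup_{x\in[0,1]^d}\dd(\nu_x,\cK_s)\geq t/2$ is closed and disjoint from $\cK_s$. Periodization changes these distances by $o(1)$, because $L\to\infty$. The large deviation upper bound, stationarity and a union bound give
\begin{equation}\label{ld}
\P\Bigl(\sup_{x\in\T}\dd(\pi_x,\cK_s)\geq t\Bigr)\leq L^de^{-N(s-o(1))}.
\end{equation}
With $s=I_0$, this and \eqref{cases} prove the last assertion of the lemma.

\smallskip

\textit{Step 3. (The set $\cG$)} For $j\geq1$, let $\delta_j$ be given by Step 1 with $t=1/j$ and $s=M$. Let $\cG^j$ be the event that $\sup_x\dd(\pi_x,\cK_M)<1/j$ and that every cube of $\cQ_1$ contains fewer than $N/j$ points of $\Phi^b_{\delta_j}$. By \eqref{pairs}, \eqref{ld} and \eqref{cases}, its complement has probability at most $n^{-27}$ for $\eps$ small depending on $j$. We set $\cG:=\bigcap_{j\leq j_\eps}\cG^j$, where $j_\eps\leq n$ tends to infinity slowly enough.

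Since $\Phi^b_\delta$ increases with $\delta$, \eqref{good} holds on $\cG$. Adding one point moves each $\pi_x$ by $O(N^{-1})$. It also creates a bounded number of bad points, since those other than the new one were mutually $4r$-separated. Hence \eqref{good} holds on $\cG^+$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.liouville}]
Let $\Gamma_m$ be the fundamental solution of $-\Delta+m$ and $\Gamma:=\Gamma_0$. Then $0\leq\Gamma_m\leq\Gamma$, and $\Gamma\in L^1+L^2$ because $d\geq5$.

\smallskip

\textit{Step 1. (Representation)} Let $\tau\in(0,1]$ be arbitrary. Since $t\log t-t+1\gtrsim\min\{|t-1|,|t-1|^2\}$, the norms $\|\rho-1\|_{L^1+L^2}$ and $\|(1-\rho)_+\|_2$ are bounded on $\cK_M$.

If $W_\tau[\rho](x)>0$, then $\dd(\rho_x,1)>\tau$. Hence $\int_{B_R(x)}|\rho-1|\geq\tau/2$ for some $R=R(\tau)$, and the part of $I(\rho)$ coming from $B_R(x)$ is at least a constant $c(\tau)>0$. By Fubini's theorem, such points $x$ form a set of measure at most $C(\tau)$. Thus $\|V\|_{L^1+L^2}\leq C(\tau)$.

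For a cube $Q$ of side $K\geq1$, the function $\Gamma*(|Q|^{-1}\1_Q)$ has norm $\lesssim K^{2-d/2}\leq K^{-1/2}$ in $L^2\cap L^\infty$. It follows that
\begin{equation}\label{average}
\fint_Q\Gamma*(|V|U)\leq C(\tau)\|U\|_\infty K^{-1/2}.
\end{equation}
The function $U+\Gamma_m*(VU)$ therefore has bounded local $L^1$-norms, and $-\Delta+m$ maps it to $mq$. By Liouville's theorem it equals a constant $c$, with $c=q$ if $m>0$:
\begin{equation}\label{representation}
U=c-\Gamma_m*(VU).
\end{equation}
Letting $K\to\infty$ in \eqref{average} shows that $c\geq0$. By \eqref{average} and \eqref{representation}, it only remains to find $\tau$ and $C$ such that $\|U\|_\infty\leq Cc$ always holds.

\smallskip

\textit{Step 2. (Compactness)} Suppose that there are none. Then there are $\tau_j\to0$ and $\rho_j,m_j,U_j,c_j$ as above with $\|U_j\|_\infty=1$ and $c_j\to0$. We have $-\Delta U_j\leq U_j+3c_j$. Hence $U_j$ is bounded in $H^1_{loc}$ and, by \eqref{sub}, we may translate so that $\int_{B_1}U_j\gtrsim1$. Along a subsequence:
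\begin{itemize}
\item $\rho_j\rightharpoonup\rho$ in $L^1_{loc}$, $W_{\tau_j}[\rho_j]\rightharpoonup W_\infty\geq0$ weakly-$*$, and $m_j\to m$;
\item $(1-\rho_j)_+\rightharpoonup v$ weakly in $L^2(\R^d)$, with $0\leq v\leq1$;
\item $U_j\to U\not\equiv0$ almost everywhere and weakly in $H^1_{loc}$.
\end{itemize}
By equi-integrability and Egorov's theorem, $\rho_jU_j\rightharpoonup\rho U$ in $L^1_{loc}$. So $(-\Delta+V_\infty+m)U=0$, with $V_\infty:=\rho-1+W_\infty$.

By \eqref{representation}, $U_j\leq c_j+\Gamma*((1-\rho_j)_+U_j)$. Since $\Gamma\in L^1+L^2$, we may pass to the limit and obtain $U\leq\Gamma*(vU)$. If $U\in L^s$ with $s\in(2,\infty]$, the inequalities of H\"older and Hardy--Littlewood--Sobolev then give $U\in L^{s'}$, with $\frac1{s'}=\frac1s+\frac12-\frac2d$. We start from $s=\infty$. As $\frac12-\frac2d>0$ and $U$ is bounded, finitely many steps yield
\begin{equation}\label{decay}
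U\in L^{\frac{2d}{d-2}}(\R^d).
\end{equation}

\smallskip

\textit{Step 3. (Absence of a bound state)} We claim that there is $\eta>0$ such that
\begin{equation}\label{coercive}
\int|\nabla\psi|^2+V_\infty\psi^2\geq\eta\int|\nabla\psi|^2\qquad\text{for all }\psi\in C_0^\infty(\R^d).
\end{equation}
If $\rho\notin\cK_{I_0}$, then $\dd(\rho_x,\cK_{I_0})>0$ for every $x$. Since $\tau_j\to0$, we get $W_{\tau_j}[\rho_j]\to1$ pointwise. Then $V_\infty=\rho\geq0$, and \eqref{coercive} holds. If $\rho\in\cK_{I_0}$, pick $t>1$ with $t^dI_0<I_*$, so that $I(\rho(\cdot/t))<I_*$. By \eqref{Istar} and a change of variables, $\int t^{-2}|\nabla\psi|^2+(\rho-1)\psi^2\geq0$. This gives \eqref{coercive} with $\eta=1-t^{-2}$.

By approximation, \eqref{coercive} extends to bounded functions in $H^1$ with compact support. Let $\chi_R$ be a cut-off function for $B_R$ in $B_{2R}$. Testing the equation for $U$ with $\chi_R^2U$, we obtain
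\[
\eta\int|\nabla(\chi_RU)|^2\leq\int|\nabla\chi_R|^2U^2\lesssim\|U\|^2_{L^{2d/(d-2)}(\R^d\setminus B_R)} .
\]
By \eqref{decay}, the right-hand side vanishes as $R\to\infty$. Sobolev's inequality then gives $U\equiv0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AL} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).
\bibitem{BBH} M.~van den Berg, E.~Bolthausen and F.~den Hollander, \emph{Brownian survival among Poissonian traps with random shapes at critical intensity}, Probab. Theory Related Fields 132 (2005).
\bibitem{BF} M.~Biskup and R.~Fukushima, \emph{Eigenvalue fluctuations for the crushed ice problem}, arXiv:2610.18013.
\bibitem{BFK} M.~Biskup, R.~Fukushima and W.~K\"onig, \emph{Eigenvalue fluctuations for lattice Anderson Hamiltonians}, SIAM J. Math. Anal. 48 (2016).
\bibitem{CM} D.~Cioranescu and F.~Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, Vol.~II, Pitman, 1982.
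\bibitem{DZ} A.~Dembo and O.~Zeitouni, \emph{Large deviations techniques and applications}, 2nd ed., Springer, 1998.
\bibitem{DvZ} K.~Dzhaparidze and J.~H.~van Zanten, \emph{On Bernstein-type inequalities for martingales}, Stochastic Process. Appl. 93 (2001).
\bibitem{FOT} R.~Figari, E.~Orlandi and S.~Teta, \emph{The Laplacian in regions with many small obstacles: fluctuations around the limit operator}, J. Stat. Phys. 41 (1985).
\bibitem{G} A.~Giunti, \emph{Derivation of Darcy's law in randomly perforated domains}, arXiv:2101.01046.
\bibitem{GHV} A.~Giunti, R.~H\"ofer and J.~J.~L.~Vel\'azquez, \emph{Homogenization for the Poisson equation in randomly perforated domains under minimal assumptions on the size of the holes}, Comm. Partial Differential Equations 43 (2018).
\bibitem{GO} A.~Gloria and F.~Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations}, Ann. Probab. 39 (2011).
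\bibitem{Kac} M.~Kac, \emph{Probabilistic methods in some problems of scattering theory}, Rocky Mountain J. Math. 4 (1974).
\bibitem{LP2} G.~Last and M.~Penrose, \emph{Martingale representation for Poisson processes with applications to minimal variance hedging}, Stochastic Process. Appl. 121 (2011).
\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.
\bibitem{MW} F.~Merkl and M.~V.~W\"uthrich, \emph{Phase transition of the principal Dirichlet eigenvalue in a scaled Poissonian potential}, Probab. Theory Related Fields 119 (2001).
\bibitem{Nash} J.~Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).
\bibitem{Oz} S.~Ozawa, \emph{Fluctuation of spectra in random media II}, Osaka J. Math. 27 (1990).
\bibitem{RT} J.~Rauch and M.~Taylor, \emph{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. 18 (1975).
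\bibitem{Sato} N.~Sato, \emph{Asymptotic analysis of Dirichlet problems in supercritically perforated domains via quantification by torsional rigidity}, arXiv:2610.33621.
\bibitem{SGR} S.~V.~Syzranov, V.~Gurarie and L.~Radzihovsky, \emph{Unconventional localization transition in high dimensions}, Phys. Rev. B 91 (2015).
\bibitem{Sz} A.-S.~Sznitman, \emph{Brownian motion, obstacles and random media}, Springer, 1998.
\bibitem{Van} M.~Vanninathan, \emph{Homogenization of eigenvalue problems in perforated domains}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).
\end{thebibliography}

\end{document}
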